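\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\log^{O(1)}n}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Sharp thresholds for triple systems and Latin squares]{On Sharp and Rainbow Thresholds for Steiner Triple Systems and Latin Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the random triple process contains a Steiner triple system as soon as it covers every pair, and we prove the analogous statement for Latin squares. Both structures therefore have the sharp threshold $2\log n/n$, which was previously known only up to a constant factor. The threshold is the same if the triples are randomly colored with the least possible number of colors and a rainbow copy is required.
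\end{abstract}
\maketitle

\section{Introduction}

The spread method of Frankston, Kahn, Narayanan, and Park~\cite{FKNP} gives the order of magnitude of many thresholds. Han and Yuan~\cite{HY}, extending work of Bell, Frieze, and Marbach~\cite{BFM}, showed that it also applies to rainbow structures with the least possible number of colors. They asked for tighter rainbow results, and for transversal results with different base graphs. In this paper we give exact results of both kinds for Steiner triple systems and Latin squares, for which even the uncolored sharp threshold was open.

\subsection{Thresholds}
A \emph{Steiner triple system} is a subset of $\Omega=\binom{[n]}3$ that covers each pair of elements of $[n]$ exactly once. It exists if and only if $n\equiv1,3\pmod 6$, which we assume whenever we discuss this case. A \emph{Latin square} is a subset of $\Omega=[n]^3$ that meets each of the $3n^2$ axis-parallel lines exactly once. In both cases the elements of $\Omega$ are called \emph{triples}, and $\Omega_p$ contains each triple independently with probability $p$. Logarithms are natural, and \emph{whp} means with probability $1-o(1)$ as $n\to\infty$.

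The threshold problem for these structures was raised by several authors; see Luria and Simkin~\cite{LS} and the accounts in~\cite{SSS,KKKMO}. Some pair or line stays uncovered until $p\sim 2\log n/n$, and the question is whether this is the only obstruction. Sah, Sawhney, and Simkin~\cite{SSS} proved the upper bound $n^{-1+o(1)}$. Kang, Kelly, K\"uhn, Methuku, and Osthus~\cite{KKKMO} improved it to $O(\log^2n/n)$. Keevash~\cite{Kee} and, independently, Jain and Pham~\cite{JP} reached $O(\log n/n)$, which to our knowledge is the best previous bound.

We show that there is no other obstruction, in the sense of hitting times.

\begin{thm}\label{main}
Reveal the triples one by one in a uniformly random order.
\begin{enumerate}
\item[(i)] For $\Omega=\binom{[n]}3$, whp a Steiner triple system is present as soon as every pair is covered.
\item[(ii)] For $\Omega=[n]^3$, whp a Latin square is present as soon as every line is met.
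\end{enumerate}
If $p=(2\log n+x)/n$ with $x\in\mathbb R$ fixed, then the probability that $\Omega_p$ contains the structure tends to $\exp(-e^{-x}/2)$ in case \textup{(i)} and to $\exp(-3e^{-x})$ in case \textup{(ii)}.
\end{thm}

The corresponding theorem for perfect matchings in complete hypergraphs is due to Kahn~\cite{Kahn}. It was transferred to clique factors by Heckel, Kaufmann, M\"uller, and Pasch~\cite{HKMP}. Our proof uses neither these results nor the earlier upper bounds.

\subsection{Rainbow thresholds}
A set of colored triples is \emph{rainbow} if its colors are distinct. The results of~\cite{HY} and~\cite{Kee,JP} together give rainbow thresholds of order $\log n/n$. We find that the colors change only the limit inside the critical window.

\begin{thm}\label{rainbow}
Let $p=(2\log n+x)/n$ with $x\in\mathbb R$ fixed, and give each triple of $\Omega_p$ an independent uniform color from $[k]$.
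\begin{enumerate}
\item[(i)] If $\Omega=\binom{[n]}3$ and $k=n(n-1)/6$, then the probability of a rainbow Steiner triple system tends to $\exp(-2e^{-x}/3)$.
\item[(ii)] If $\Omega=[n]^3$ and $k=n^2$, then the probability of a rainbow Latin square tends to $\exp(-4e^{-x})$.
\end{enumerate}
\end{thm}

\subsection{Transversal versions}
Both theorems follow from a statement about triangle decompositions. Let $K$ be either $K_n$, which has a single part, or $K_{n,n,n}$, which has parts $V_0,V_1,V_2$. In the tripartite case we direct the edges from $V_i$ to $V_{i+1}$, with indices modulo $3$. Graphs and triangles are identified with their edge sets. A subgraph of $K_n$ is \emph{divisible} if its degrees are even and its size is a multiple of $3$. A subgraph of $K_{n,n,n}$ is \emph{divisible} if every vertex has equal in-degree and out-degree. Removing a divisible graph, such as a triangle, preserves divisibility.

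\begin{defn}
A pair $(G,\cT)$ is \emph{$\alpha$-dense} if $G\subseteq K$ is divisible, $\Delta(K\setminus G)\le\alpha n$, and $\cT$ is a family of triangles of $G$ such that every edge of $G$ lies in at least $(1-\alpha)n$ of them.
\end{defn}

We associate two hypergraphs with such a pair, and call their vertices \emph{points} and their edges \emph{blocks}.
\begin{itemize}
\item In the \emph{plain hypergraph}, the points are the edges of $G$ and the blocks are the members of $\cT$. Here we put $N=n$.
\item In the \emph{transversal hypergraph}, there are $k=|G|/3$ further points, called colors, and the blocks are all sets $t\cup\{i\}$ with $t\in\cT$ and $i$ a color. Here we put $N=nk$.
\end{itemize}
The second is the model $\cT\times[k]$ of~\cite{HY}. In both hypergraphs there are $\Theta(n^2)$ points, all degrees lie in $[(1-\alpha)N,N]$, and all codegrees are at most $N/n$.

\begin{thm}\label{hit}
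There is an absolute constant $\alpha>0$ with the following property. Let $\cH$ be the plain or transversal hypergraph of an $\alpha$-dense pair, and order its blocks uniformly at random. Then whp the shortest initial segment that covers all points contains a perfect matching of $\cH$.
\end{thm}

For example, let $G_1,\dots,G_n\subseteq K_{n,n}$ have minimum degree at least $(1-\alpha)n$, with every edge of $K_{n,n}$ in at least $(1-\alpha)n$ of them. Reveal the pairs $(e,i)$ with $e\in G_i$ in random order. Stop when each edge has appeared and none of the $n$ revealed graphs has an isolated vertex. Then whp $K_{n,n}$ decomposes into $n$ perfect matchings, one from each revealed graph.

\subsection{Spreadness}
The usual approach builds a spread measure first and exposes the random blocks afterwards, which loses a constant factor. We first expose about half of the blocks. We then build a measure on perfect matchings that consist mostly of exposed blocks. The blocks still missing are spread so well that the rest of the process supplies them, whatever the constant in the spread theorem.

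\begin{thm}\label{spread}
Let $c=1/3600$. For every $\eps>0$ there is $\alpha>0$ such that the following holds for large $n$. Let $\cH$ be the plain or transversal hypergraph of an $\alpha$-dense pair. Suppose that in $\cW\subseteq\cH$ every point has degree $(1\pm\alpha)\log n$ and all codegrees are at most $4$. Then there is a random perfect matching $M$ of $\cH$ such that every matching $T$ of $\cH$ satisfies
\[
\E\,(cN)^{|T\cap (M\setminus\cW)|}\le 2e^{\eps|T|}.
\]
\end{thm}

It is essential that $c$ does not depend on $\eps$. The conclusion gives spreadness in the sense of Spiro~\cite{Spiro} with only $O(\log n/\log(1/\eps))$ scales.

Several ingredients come from earlier work. A single absorber for all divisible subgraphs of a reserve is an omni-absorber in the sense of Delcourt and Postle~\cite{DP2}. Building one from integral decompositions follows Keevash~\cite{Kee2}. Our boosters are the spheres of Kwan, Sah, Sawhney, and Simkin~\cite{KSSS}, taken with logarithmic length. Boosters were used to improve spread by Delcourt, Kelly, and Postle~\cite{DKP}; see also the recent spread measures on Latin squares of Lesgourgues and Postle~\cite{LP}. Using an already exposed random hypergraph to improve spread goes back to~\cite{SSS}. Random edge partitions of decreasing density appear in~\cite{KKKMO}, and the local lemma distribution is used for spread in~\cite{JP}.

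\medskip
Section~\ref{sec:abs} constructs the absorber. Theorem~\ref{spread} is proved in Section~\ref{sec:spread}, Theorem~\ref{hit} in Section~\ref{sec:hit}, and Theorems~\ref{main} and~\ref{rainbow} in Section~\ref{sec:main}. Section~\ref{sec:rem} lists some further problems, and the appendix contains a lemma on fractional decompositions. Throughout, $n$ is sufficiently large.

\section{A spread absorber}\label{sec:abs}

Put $\xi=\exp(-\sqrt{\log n})$. Then $\xi=n^{-o(1)}$, and $\xi$ is smaller than any fixed power of $1/\log n$. A \emph{packing} is a family of edge-disjoint triangles. We write $o(|F|)$ for $|F|$ times a quantity that tends to $0$ with $n$, uniformly in $F$.

\begin{lem}\label{absorber}
Let $(G,\cT)$ be $\alpha$-dense with $\alpha\le1/200$, and let $X\subseteq G$ satisfy $\Delta(X)\le\xi n$. There is a random pair $(A,\cB)$, with $A\subseteq G\setminus X$ and $\cB\subseteq\cT$, having the following properties.
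\begin{enumerate}
\item[(A1)] Always $\Delta(A)\le\xi^{1/3}n$, and $\cB$ contains a triangle decomposition of $L\cup A$ for every divisible $L\subseteq X$.
\item[(A2)] For fixed $C>0$ and every $F\subseteq G$, we have $\E(\log n)^{C|F\cap A|}\le e^{o(|F|)}$.
\item[(A3)] There is an absolute constant $C$ such that every packing $T$ with union $F$ satisfies
\[
\E\,(n/6)^{|T\cap\cB|}\le e^{o(|T|)}(\log n)^{C|F\cap X|}.
\]
\end{enumerate}
\end{lem}

We use two gadgets. In the tripartite case their new vertices are assigned to parts as indicated.

\emph{Discs.} Let $x_1\dots x_l$ be a closed trail with $3\mid l$ and $l\ge6$, directed in the tripartite case. Add new vertices $y_1,\dots,y_l$, with $y_i$ in the part of $x_{i+2}$ and indices modulo $l$. The \emph{black} triangles are
\[
x_ix_{i+1}y_i,\qquad y_1y_{3j+2}y_{3j+3},\qquad y_{3j+3}y_{3j+4}y_{3j+5},\qquad y_1y_{l-1}y_l,
\]
and the \emph{white} triangles are $x_{i+1}y_iy_{i+1}$ and $y_1y_{3j+3}y_{3j+5}$, where $i\in[l]$ and $0\le j\le l/3-2$. The white triangles decompose the new edges. The black triangles decompose the new edges together with the trail.

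\emph{Boosters.} Let $g$ be the least odd integer with $g\ge\log n$. Given a triangle $xyz$, add a new vertex $w$ in the part of $x$. Add a path $y=b_0,b_1,\dots,b_g=z$ with new inner vertices, alternating between the parts of $y$ and $z$. Join $w$ to $b_0,\dots,b_g$ and $x$ to $b_1,\dots,b_{g-1}$. We call $x$ and $w$ the \emph{poles}. The new edges are decomposed by
\[
wb_{i-1}b_i\ \ (i\text{ odd}),\qquad xb_{i-1}b_i\ \ (i\text{ even}),
\]
and the new edges together with $xyz$ are decomposed by
\[
xb_{i-1}b_i\ \ (i\text{ odd}),\qquad wb_{i-1}b_i\ \ (i\text{ even}),\qquad wyz.
\]
The triangles in these two displays are the \emph{booster triangles}.

\begin{proof}[Proof of Lemma~\ref{absorber}]
We build an abstract graph by attaching new vertices to $V(K)$, and then map the new vertices randomly into $V(K)$.

\smallskip\noindent\emph{Step 1: matrices.}
Choose $s=2^d$ between $3\sqrt\xi\,n$ and $6\sqrt\xi\,n$. Let $R=\{0,1\}^d$, and let $\pi:V(K)\to R$ have fibers of size at most $4n/s$. Let $Z$ be a set of size $s$. Since $8\xi n^2/s<s$, we can greedily choose $\chi:X\to Z$ so that distinct edges meeting a common fiber get distinct values.

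Consider matrices with rows indexed by $V(K)\sqcup R$ and columns by $Z$. For $u\in V(K)$, let $Z_u$ be the set of values of $\chi$ at $u$. For $a\in R$, let $Z_a=Z$. A \emph{cell} is a pair $(a,\zeta)$ with $a$ a row and $\zeta\in Z_a$. Each row or column has $O(s)$ cells, and there are $O(\xi n^2)$ cells in all.

A \emph{link} is a pair $(u,\pi(u))$ or an edge of the cube $R$. For each link $(a,a')$ we have $Z_a\subseteq Z_{a'}$. Fix a graph on $Z_a$, of degree bounded by an absolute constant, in which every set $S$ has at least $\min\{|S|,|Z_a\setminus S|\}$ outgoing edges. Such expanders exist on any number of vertices. Each edge $\zeta\zeta'$ of this graph gives a \emph{rectangle}, namely the matrix with $+1$ at $(a,\zeta),(a',\zeta')$ and $-1$ at $(a,\zeta'),(a',\zeta)$. A given $\zeta$ lies in $Z_u$ for at most two vertices $u$ of a fiber, so each cell is in $O(d)$ rectangles.

Let $f$ be a $\{0,\pm1\}$-matrix with zero row and column sums, supported on cells whose rows are in $V(K)$. We claim that
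\begin{equation}\label{eq:rect}
f\text{ is an integer combination of rectangles with coefficients }O(d^2).
\end{equation}
By the max-flow min-cut theorem, an integer vector on $Z_a$ with sum zero and entries in $[-b,b]$ is the divergence of an integer flow bounded by $b$ on the expander. Thus we can move such a vector between the two rows of a link, using rectangles with coefficients at most $b$ in absolute value.

First move each row $u$ into row $\pi(u)$. Now suppose that all nonzero rows lie in a subcube of $R$ and have entries in $[-d,d]$. Two linked rows can be replaced by two integer rows, each of sum zero, that have the same total and differ entrywise by at most $1$. This is possible because their total has an even number of odd entries. Do this for all edges of the subcube, one direction at a time. Each entry ends within $d/2$ of the average of its column, which is zero. Then move each row in one half of the subcube into its neighbor in the other half. The dimension drops, and the entries again lie in $[-d,d]$. When one row remains, it is zero because the column sums vanish. Each link was used $O(d)$ times with $b=O(d)$, which proves \eqref{eq:rect}.

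\smallskip\noindent\emph{Step 2: circuits.}
Locate each row $u\in V(K)$ at the vertex $u$, and the elements of $R\sqcup Z$ at distinct vertices of $K$. For every cell, add $\lceil\log^4n\rceil$ paths from the location of its row to that of its column, and equally many paths back. All inner vertices are new, and a path is closed if the two locations coincide. The paths have length $3$ if $K=K_n$. In the tripartite case they are directed and have length $3$, $4$, or $5$. Consider all closed trails of the following kinds:
\begin{enumerate}
\item[(a)] two opposite paths of one cell;
\item[(b)] four paths going around the cells of a rectangle, in either direction;
\item[(c)] an edge $uv\in X$ traversed from $u$ to $v$, then a path from $v$ to $\chi(uv)$, then a path from $\chi(uv)$ to $u$. If $K=K_n$, both directions of $uv$ are allowed.
\end{enumerate}

Let $L\subseteq X$ be divisible, and give it an Eulerian orientation if $K=K_n$. Take one trail of kind (c) for each edge of $L$. In each cell, count the paths used from row to column minus those used from column to row. This gives a matrix $f$ as in \eqref{eq:rect}. We can therefore add edge-disjoint trails of kind (b), using $O(d^3)$ paths per cell, until all these differences are zero. The unused paths then pair up into trails of kind (a).

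In the tripartite case all these trails are directed, so their lengths are multiples of $3$. We call them \emph{circuits}. If $K=K_n$, the trails of kinds (a) and (b) are again called circuits, but those of kind (c) have length $7$ and must be grouped. List $X$ as $e_1,\dots,e_{|X|}$ and pick $v_i\in e_i$. For $1\le i<|X|$, add three \emph{carriers} of index $i$. Each consists of two new paths, of lengths $3$ and $4$, between $v_i$ and $v_{i+1}$. A union of three or six trails, taken from the carriers of indices $i-1,i$ and at most one trail of kind (c) through $e_i$, is a closed trail through $v_i$. We call it a circuit too.

Given $L$, for $i=1,2,\dots$ group the unused carriers of index $i-1$ with the trail through $e_i$, if $e_i\in L$. Add at most two carriers of index $i$ to make the size of the group divisible by $3$. The last group needs no addition, since $3$ divides $|L|$ and the number of carriers.

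Thus, for every divisible $L\subseteq X$, the union of $L$ and all added paths decomposes into circuits. Each circuit has length at most $42$, and each edge is in $\pl$ circuits.

\smallskip\noindent\emph{Step 3: the absorber.}
Attach a disc to every circuit, and then a booster to every black or white triangle. Given $L$, use the black triangles for the circuits in its decomposition and the white triangles for all other circuits. Each booster can be decomposed with or without its triangle $xyz$. Hence $L$ together with all added edges decomposes into booster triangles.

There are at most $\xi n^2\pl$ new vertices, each of degree $\pl$. Each vertex of $K$ has degree at most $s\pl$ in the abstract graph, in which we include $X$.

We map the new vertices into $V(K)$ one at a time, in $50$ rounds, each round being an independent set. Five rounds are used for the paths and carriers, $42$ for the discs, one for the poles $w$, and two for the vertices $b_i$. A new vertex $v$ has at most $50$ earlier neighbors and completes at most four booster triangles. Choose its image uniformly among the vertices of its part such that:
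\begin{itemize}
\item the edges to its earlier neighbors go to unused edges of $G\setminus X$;
\item the booster triangles it completes go to members of $\cT$;
\item the image differs from that of every placed vertex having a common new neighbor with $v$;
\item the image has so far been chosen fewer than $\sqrt\xi\,n$ times.
\end{itemize}
By the last rule, the abstract degrees of the vertices mapped to any one vertex sum to at most $\xi^{1/3}n$. We call this the \emph{load bound}. The rules thus exclude at most $(54\alpha+o(1))n$ vertices, so there are always at least $n/2$ choices. The first and third rules make the map injective on edges. Let $A$ be the image of the added edges and $\cB$ the image of the booster triangles. Then (A1) holds.

\smallskip\noindent\emph{Step 4: the spread estimates.}
Condition on some initial rounds. A \emph{pattern} $\sigma$ prescribes the images of $|\sigma|$ of the remaining vertices. Suppose we have a family of patterns, each with a weight $\omega(\sigma)$ and an \emph{owner}. Let $W$ be the largest product of weights over a set of patterns that all occur, have disjoint domains, and have distinct owners. Each prescribed image has conditional probability at most $2/n$, so
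\begin{equation}\label{eq:pattern}
\E W\le\prod_{o}\Big(1+\sum_{\sigma\text{ owned by }o}\omega(\sigma)(2/n)^{|\sigma|}\Big).
\end{equation}

For (A2), consider one round. A vertex that creates an edge of $F$ gives a one-vertex pattern of weight $(\log n)^{50C}$, owned by that edge. By the load bound, an edge owns at most $2\xi^{1/3}n$ patterns. Each of the $50$ rounds thus contributes at most $(1+4\xi^{1/3}(\log n)^{50C})^{|F|}$, which proves (A2).

For (A3), put $\mu=n/6$. Let $A_0$ consist of $X$ and the edges created before the poles $w$ are placed. Let $A_1$ consist of $A_0$ and all edges $wy,wz$.

First condition on all but the last two rounds. Call a position $i\in[g]$ of a booster \emph{hit} if $xb_{i-1}b_i$ or $wb_{i-1}b_i$ is mapped into $T$. As $T$ is a packing, only one of the two can be, and the poles alternate along consecutive hit positions. A maximal interval of $j$ hit positions gives a pattern of weight $\mu^j$ on its new vertices $b_i$, and these patterns have disjoint domains. The owner is the triangle $t\in T$ at position $g$ if the interval contains $g$, and the one at its first position otherwise.

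Such a pattern is determined by $j$, the abstract triangle mapped to $t$, and the bijection between these two triangles. Indeed, each further triangle contains an edge already known, and so is determined in the packing $T$. We bound the inner sum in \eqref{eq:pattern} in three cases.
\begin{itemize}
\item If the interval contains neither $1$ nor $g$, it prescribes $j+1$ vertices. Some pole is mapped to a vertex of $t$, so the load bound leaves $O(\xi^{1/3}n)$ choices. The contribution is $O(\xi^{1/3}n)\sum_j\mu^j(2/n)^{j+1}=o(1)$.
\item If it contains exactly one of $1$ and $g$, it prescribes $j$ vertices. Now $t$ contains an edge of $A_1$, which leaves $\pl$ choices. The contribution is $\pl$.
\item If it is all of $[g]$, then again $t$ contains an edge of $A_1$ and there are $\pl$ choices. Each contributes $\mu^g(2/n)^{g-1}\le 3^{-g}n\le1$.
\end{itemize}
So the booster triangles other than $wyz$ contribute, in conditional expectation, at most $e^{o(|T|)}\Lambda^{|F\cap A_1|}$ for some $\Lambda=\pl$.

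Next condition only on the rounds before the poles. A pole with $wy$ or $wz$ mapped to $f\in F$ gives a one-vertex pattern owned by $f$. Give it weight $\mu\Lambda^2$ if $wyz$ is mapped into $T$, and $\Lambda^2$ otherwise. By the load bound, patterns of the second sort contribute $o(1)$ for each $f$. Patterns of the first sort exist only if the triangle of $T$ through $f$ has an edge in $A_0$. In that case there are $\pl$ of them, each contributing at most $\Lambda^2$. By \eqref{eq:pattern}, the conditional expectation of $\mu^{|T\cap\cB|}$ is at most $e^{o(|T|)}(\log n)^{O(|F\cap A_0|)}$. Since $A_0\subseteq X\cup A$, (A3) now follows from (A2).
\end{proof}

\section{Proof of Theorem~\ref{spread}}\label{sec:spread}

We need two known results. The first is the conditional form of the Lov\'asz local lemma.

\begin{lem}[\cite{HSS}]\label{lll}
Consider finitely many bad events determined by independent variables. Suppose that each has probability at most $\eta\le1/4$ and shares variables with at most $1/(4\eta)$ others. Then with positive probability none occurs. Conditioning on this multiplies the probability of an event that shares variables with $b$ bad events by at most $e^{4\eta b}$.
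\end{lem}

The second is a case of the ``nibble with reserves'' theorem of Delcourt and Postle.

\begin{thm}[\cite{DP1}; see also \cite{DP2}]\label{nibble}
For every $r$ there is $\sigma>0$ such that the following holds for large $D$. Let $\cJ_1,\cJ_2$ be $r$-uniform hypergraphs with $V(\cJ_1)\cap V(\cJ_2)=P$, whose union has codegrees at most $\sqrt D$. Suppose that:
\begin{itemize}
\item in $\cJ_1$, all degrees are at most $D$ and the vertices of $P$ have degree at least $D-\sqrt D$;
\item in $\cJ_2$, each edge has exactly one vertex in $P$, the vertices of $P$ have degree at least $D^{1-\sigma}$, and all other vertices have degree at most $D$.
\end{itemize}
Then $\cJ_1\cup\cJ_2$ has a matching that covers $P$.
\end{thm}

Given disjoint sets of points $P,Q^1,Q^2$, say that a block has \emph{type $0$} if it lies in $P$. It has \emph{type $j\in\{1,2\}$} if one of its points is in $P$ and the others are in $Q^j$.

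\begin{cor}\label{cover}
Let $\theta>0$ and let $D$ be large in terms of $\theta$. Consider a $3$- or $4$-uniform family of blocks of these types, with codegrees at most $4$. Suppose that each point of $P$ is in $(1\pm\theta)D$ blocks of type $0$ and at least $3\theta D$ blocks of each other type. Suppose also that each point of $Q^1\cup Q^2$ is in at most $D$ blocks. Then the family has a matching that covers $P$.
\end{cor}

\begin{proof}
Let $\cJ_1$ consist of all blocks of type $0$ and enough blocks of type $1$ to give each point of $P$ degree exactly $D'=\lfloor(1+\theta)D\rfloor$. Let $\cJ_2$ consist of the blocks of type $2$. Apply Theorem~\ref{nibble} with $D'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spread}]
Let $\beta\le1/10$ be the absolute constant of Lemma~\ref{frac} in the appendix, and let $D$ be a sufficiently large absolute constant. Choose $\rho\le1/100$ with $256D\rho\le\eps/2$, and then choose $\alpha$ small in terms of $\beta$ and $\rho$. Put $\rho_i=2^{-i}\rho$, and let $m$ be least with $\rho_m\le\xi$. The construction aborts if any property stated to hold whp fails.

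\smallskip\noindent\emph{Step 1: the reserve and the absorber.}
Put each edge of $G$ independently into $Y_m^1$ or $Y_m^2$, with probability $\beta\rho_m$ each. Let $X=Y_m^1\cup Y_m^2$. Whp $\Delta(X)\le\xi n$, and we take $(A,\cB)$ from Lemma~\ref{absorber}.

The set $F$ of edges sharing a block of $\cW$ with a given point has size at most $6\log n$. By (A2) and the choice of $X$, we have $\E(\log n)^{|F\cap(X\cup A)|}\le n^{o(1)}$. By Markov's inequality, whp $|F\cap(X\cup A)|\le\frac\alpha4\log n$ for every point. Discard the blocks of $\cW$ that meet $X\cup A$. Every point outside $X\cup A$ then has degree $(1\pm2\alpha)\log n$.

\smallskip\noindent\emph{Step 2: the classes.}
Put each point outside $X\cup A$ independently into one class. For $1\le i<m$, the class $E_i$ has probability $\rho_i$, and the classes $Y_i^1,Y_i^2$ have probability $\beta\rho_i$ each. The class $E_0$ has the remaining probability, which is at least $1-2\rho$. Write $q(Q)$ for the probability of a class $Q$, including $Y_m^1$ and $Y_m^2$, and put $Y_i=Y_i^1\cup Y_i^2$.

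At each point outside $X\cup A$, count the remaining blocks of $\cW$ whose other points are all in $E_0$. For $j=1,2$, count also those whose other points are all in $Y_1^j$, and those with one other point in $E_0$ and the rest in $Y_1^j$. The bad event at this point is that one of the five counts differs from its mean by more than $\alpha\log n$. It depends on at most $6\log n$ points, each affecting a count by at most $4$. By the bounded differences inequality, its probability is at most $n^{-\alpha^2/50}$. Each point affects at most $6\log n$ bad events.

Condition on no bad event occurring. By Lemma~\ref{lll}, the probability of an event that depends on $b$ points grows by a factor of at most
\begin{equation}\label{eq:inflate}
\exp\big(24\,b\,n^{-\alpha^2/50}\log n\big)\le2^b.
\end{equation}

Whp the following hold for every set $U$ of at most $30$ vertices, every part $V$ of $K$ (disjoint from $U$ in the tripartite case), and all classes other than $E_0$.
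\begin{enumerate}
\item[(T1)] For any classes $(Q_u)_{u\in U}$, at most $4n\prod_uq(Q_u)$ vertices $v\in V$ satisfy $uv\in Q_u$ for all $u\in U$.
\item[(T2)] For any class $Q$, the number of $v\in V$ that are joined in $Q$ to all of $U$, and form a member of $\cT$ with every edge of $G[U]$, is $(1+O(\alpha))q(Q)^{|U|}n$.
\end{enumerate}
Here and below, the constants in $O(\alpha)$ are absolute. For the two classes in $X$, Chernoff's inequality gives both properties, with $2$ in place of $4$ in (T1). Given $X$ and $A$, and before the conditioning, each remaining count is a sum of independent indicators. Since $\Delta(X\cup A)=o(n)$ and $q(Q)=n^{-o(1)}$, each remaining requirement fails with probability $\exp(-n^{1-o(1)})$. It depends on at most $30n$ points, so this bound survives multiplication by the left side of \eqref{eq:inflate}. A union bound finishes the verification.

\smallskip\noindent\emph{Step 3: using $\cW$.}
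Let $r\in\{3,4\}$ be the size of the blocks. Apply Corollary~\ref{cover} to the blocks of $\cW$ of the three types for $P=E_0$ and $Q^j=Y_1^j$. Take $\theta=(\beta\rho_1)^3/4$ and degree parameter $q(E_0)^{r-1}\log n$. The hypotheses hold because no bad event occurs and $\alpha$ is small. We obtain a matching $M_0\subseteq\cW$ that covers $E_0$ and otherwise uses only points of $Y_1$.

\smallskip\noindent\emph{Step 4: the remaining edges.}
We now ignore the colors and regard the classes as graphs. For $i=1,\dots,m-1$, let $H_i$ consist of $E_i$ and the edges of $Y_i$ not yet covered. We shall cover $H_i$ by a packing $M_i\subseteq\cT$ inside $H_i\cup Y_{i+1}$, so that every set $S$ of triangles satisfies
\begin{equation}\label{eq:stage}
\mathbb P(S\subseteq M_i\mid\text{all earlier choices})\le\Big(\frac{4D}{\rho_i^2n}\Big)^{|S|}.
\end{equation}

The uncovered edges form a divisible graph, consisting of $H_i$, the classes of larger index, and $A$. The graph $A$ is divisible by (A1). Hence, in the tripartite case, (T2) shows that in-degrees and out-degrees in $H_i$ differ by $O(\alpha\rho_in)$.

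Define types using $P=H_i$ and $Q^j=Y_{i+1}^j$. Lemma~\ref{frac} gives weights in $[0,2/(\rho_i^2n)]$ to the triangles of $\cT$ of type $0$, with total $1+O(\alpha)$ at every edge of $H_i$. Give weight $1/(\rho_i^2n)$ to the triangles of $\cT$ of types $1$ and $2$. By (T2), each of these two types has total $(1+O(\alpha))\beta^2/4$ at every edge of $H_i$. By (T1), the total at an edge of $Y_{i+1}$ is at most $5\beta\le1/2$.

We now thin these triangles to bounded degree. Choose $d_0\in[\sqrt n,2\sqrt n]$ with $d_0/D$ a power of $2$, and put $d_h=2^{-h}d_0$. In round $0$, keep each triangle with probability $d_0$ times its weight. In round $h\ge1$, keep each surviving triangle with probability $1/2$. Stop after the round with $d_h=D$.

In round $h$, we condition on the count of each type at each edge being within $d_h^{2/3}$ of its mean. By induction, this count divided by $d_h$ differs from the corresponding total weight by at most $\sum_{h'\le h}d_{h'}^{-1/3}\le5D^{-1/3}$. In particular, the means are at most $2d_h$. So the bad event at an edge has probability at most $\eta_h=6\exp(-d_h^{1/3}/5)$, and it shares variables with at most $24d_h^2$ others. Thus Lemma~\ref{lll} applies.

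Each triangle affects three bad events per round, and $\exp(12\sum_h\eta_h)\le2$ as $D$ is large. Therefore a set $S$ survives all rounds with probability at most the right side of \eqref{eq:stage}. The surviving triangles satisfy Corollary~\ref{cover} with $\theta=\beta^2/20$, and we choose $M_i$ among them.

After these stages the uncovered graph is $L\cup A$ for some $L\subseteq X$. Both $L\cup A$ and $A$ are divisible, hence so is $L$. Let $M_m\subseteq\cB$ decompose $L\cup A$, and put $M'=M_1\cup\dots\cup M_m$. In the transversal case exactly $|M'|$ colors are unused by $M_0$. We assign them to the triangles of $M'$ by a uniformly random bijection. Then $M=M_0\cup M'$ is a perfect matching of $\cH$, and $M\setminus\cW\subseteq M'$.

\smallskip\noindent\emph{Step 5: the estimate.}
Fix $X,A,\cB$ and a matching $S$. We bound the probability that the construction succeeds and $S\subseteq M'$, by summing over the stage $i$ at which each block is chosen.

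A triangle chosen at stage $m$ lies in $\cB$. A triangle chosen at stage $i<m$ has all its edges in $E_i\cup Y_i\cup Y_{i+1}$. By \eqref{eq:inflate}, this requirement contributes a factor of at most $4\rho_i$ for each of its edges outside $X$. The triangle has no edge in $X$, or else it has two and $i=m-1$. Multiplying by the factor in \eqref{eq:stage} and summing over $i<m$ gives at most
\[
w_t=\begin{cases}256D\rho/n&\text{if }|t\cap X|=0,\\ 8D/(\rho_mn)&\text{if }|t\cap X|=2,\\ 0&\text{otherwise.}\end{cases}
\]
In the transversal case, each color of $S$ must also lie outside $E_0$, which contributes $4\rho$. By (T2), $|M'|\ge\rho n^2/24\ge\rho k/24$, since $M'$ covers the edges of $E_1$. So the bijection contributes at most $(e/|M'|)^{|S|}\le(66/(\rho k))^{|S|}$.

The blocks of $S$ are disjoint, so the requirements on classes concern distinct points and their factors multiply. In both cases the probability is at most
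\[
(300n/N)^{|S|}\prod_{t\in S}\big(\mathbf 1_{t\in\cB}+w_t\big),
\]
where we identify a block with its triangle. Multiply by $(cN)^{|S|}$ and sum over $S\subseteq T$. Since $300c=1/12$, we get
\[
\E\big[(cN)^{|T\cap M'|}\mathbf 1_{\rm success}\mid X,A,\cB\big]\le(n/6)^{|T\cap\cB|}\prod_{t\in T}(1+nw_t).
\]
The numbers $w_t$ depend only on $X$. Average over $(A,\cB)$ using (A3), and then over $X$. The sets $t\cap X$ are independent for $t\in T$, and
\[
\E\big[(1+nw_t)(\log n)^{C|t\cap X|}\big]\le1+256D\rho+O\big(\rho_m(\log n)^{3C}\big).
\]
Hence $\E[(cN)^{|T\cap M'|}\mathbf 1_{\rm success}]\le e^{\eps|T|}$. The construction succeeds whp, so conditioning on success proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{hit}}\label{sec:hit}

We use Spiro's theorem in the following form.

\begin{thm}[{\cite[Theorem 1.3]{Spiro}}]\label{spiro}
There is an absolute constant $K_0$ with the following property. Let $\ell_1>\dots>\ell_\lambda=1$, and let $\cJ$ be a nonempty $\ell_1$-uniform multi-hypergraph on $V$. Suppose that whenever $i<\lambda$, $j\ge\ell_{i+1}$, and $T$ is a subset of an edge with $|T|\le\ell_i$, at most $q^j|\cJ|$ edges meet $T$ in at least $j$ elements. Then a uniformly random subset of $V$ of any given size at least $K_0\lambda q|V|$ contains an edge with probability at least $1-1/\lambda$.
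\end{thm}

Give the blocks of $\cH$ independent uniform labels in $[0,1]$. Let $\cH(s)$ consist of the blocks with label at most $s\log n/N$, and let $\tau$ be the least $s$ for which $\cH(s)$ covers all points. A point is \emph{exceptional} if its degree in $\cH(1)$ is not $(1\pm2\alpha)\log n$. We first dispose of these points.

\begin{lem}\label{exceptional}
Let $0<\alpha\le1/100$ and $\gamma=\alpha^2/4$. Whp $\tau>1.9$, and there is a matching $M_*\subseteq\cH(\tau)$ such that:
\begin{enumerate}
\item[(i)] $M_*$ covers all exceptional points, and each of its blocks contains one;
\item[(ii)] each vertex of $K$ lies in at most $n^{1-\gamma/2}$ triangles of $M_*$;
\item[(iii)] the subhypergraph of $\cH(1)$ induced on the points not covered by $M_*$ has all degrees $(1\pm3\alpha)\log n$ and all codegrees at most $4$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two moments of the number of uncovered points give $1.9<\tau<2.1$ whp. The probability that $\cH(2.1)$ has a codegree exceeding $4$ is $O(n^4(\log n/n)^5)$. We intersect all events below with the event that it has none.

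Fix boundedly many points, and condition on boundedly many blocks lying in $\cH(2.1)$. At each of these points, count only the other blocks that contain no further fixed point. These counts are independent and differ from the true degrees by $O(1)$. By Chernoff's inequality, $j$ given points are therefore all exceptional with conditional probability at most $n^{-\gamma j}$. Fix $j=\lceil3/\gamma\rceil$, and call a point \emph{small} if its degree in $\cH(1.9)$ is at most $16j$. Small points are exceptional. Two given points are both small with conditional probability at most $n^{-3.8(1-\alpha)+o(1)}\le n^{-3}$.

Call two points \emph{close} if they lie in one block, or in two intersecting blocks, of $\cH(2.1)$. The expected number of connected configurations of boundedly many blocks in $\cH(2.1)$ is at most $n^{2+o(1)}$. So whp no point is close to $j$ exceptional points, and no two distinct small points are close.

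Choose a block of $\cH(\tau)$ through each small point. These blocks are disjoint. Then treat the other exceptional points in turn. For each one not yet covered, choose a block of $\cH(1.9)$ through it that is disjoint from all earlier choices. To see that this is possible, let $x$ be any uncovered point. Fewer than $j$ chosen blocks meet a block of $\cH(2.1)$ through $x$, and each meets at most $16$ of them. So fewer than $16j$ blocks through $x$ are unavailable. This proves (i), and also (iii).

For (ii), fix a vertex $v$. Count the $j$-tuples of disjoint blocks of $\cH(2.1)$ in which every block contains an exceptional point and has $v$ in its triangle. Their expected number is at most $n^{(1-\gamma)j+o(1)}$. If (ii) fails at $v$, there are at least $\frac12n^{(1-\gamma/2)j}$ such tuples. This has probability at most $n^{-3/2+o(1)}$, and a union bound finishes the proof.
\end{proof}

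\begin{proof}[Proof of Theorem~\ref{hit}]
Choose $\eps$ with $1/\eps\ge2$ an integer and $\log(1/\eps)\ge200K_0/c$. Choose $\alpha\le1/100$ so that Theorem~\ref{spread} holds with $\eps$ and $3\alpha$.

Reveal $\cH(1)$, and then the labels of all blocks containing an exceptional point. This information decides whether the conclusion of Lemma~\ref{exceptional} holds. Assume that it does, and choose $M_*$ using only this information.

Deleting the points of $M_*$ leaves a hypergraph $\cH'$ of the same kind as $\cH$. By (ii), it belongs to a $3\alpha$-dense pair and has parameter $N'\ge N/2$. By (iii), Theorem~\ref{spread} applies to $\cW=\cH'\cap\cH(1)$, and gives a random perfect matching $M$ of $\cH'$. By (i), the labels of the blocks in $\cH'\setminus\cW$ are independent and uniform in $(\log n/N,1]$. Each of these blocks is therefore in $\cH(1.9)\subseteq\cH(\tau)$ with probability at least $0.9\log n/N$.

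Represent the law of $M\setminus\cW$ by a multi-hypergraph $\cJ$ on $\cH'\setminus\cW$, increasing no probability by a factor of more than $2$. Let $\ell_1=|M|$, and repeat the edges so that $|\cJ|\ge N^{\ell_1}$. Pad each edge with its own dummy elements to size $\ell_1$. Define $\ell_{i+1}=\lceil\eps\ell_i\rceil$ until $\ell_\lambda=1$. Then
\[
\lambda=(2+o(1))\frac{\log n}{\log(1/\eps)}.
\]
Let $T$ be a subset of an edge with $|T|\le\ell_i$, and let $\ell_{i+1}\le j\le\ell_1$. The blocks in $T$ form a matching, and only one edge of $\cJ$ contains any dummy element of $T$. By Theorem~\ref{spread} and Markov's inequality, the proportion of edges meeting $T$ in at least $j$ elements is at most
\[
4e^{\eps\ell_i}(cN')^{-j}+N^{-\ell_1}\le\Big(\frac{25}{cN}\Big)^j.
\]
Thus Theorem~\ref{spiro} applies with $q=25/(cN)$, and $K_0\lambda q\le0.4\log n/N$.

A binomial subset of $V(\cJ)$ of density $0.9\log n/N$ whp has at least $K_0\lambda q|V(\cJ)|$ elements, and it is uniform given its size. Hence whp it contains an edge of $\cJ$. It follows that whp $\cH(1.9)$ contains a perfect matching of $\cH'$. Adding $M_*$ gives a perfect matching of $\cH$ in $\cH(\tau)$.
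\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{rainbow}}\label{sec:main}

Take $G=K$, and let $\cT$ contain all its triangles. This pair is $\alpha$-dense for large $n$, and its triangle decompositions are the Steiner triple systems or the Latin squares. Theorem~\ref{hit} for the plain hypergraph gives the hitting time statements in Theorem~\ref{main}.

Let $p=(2\log n+x)/n$, and consider three models: $\cT_p$, the transversal model $(\cT\times[k])_{p/k}$, and $\cT_p$ with a random $k$-coloring. In each model, for fixed $j$, any $j$ given points are all uncovered with probability
\[
\exp(-jpn+o(1))=(1+o(1))\big(e^{-x}n^{-2}\big)^j.
\]
If there are $(a+o(1))n^2$ points, the method of moments shows that all are covered with probability tending to $\exp(-ae^{-x})$. Without colors, $a=1/2$ for $K_n$ and $a=3$ for $K_{n,n,n}$. With colors, these values become $2/3$ and $4$. By Theorem~\ref{hit}, in the first two models the probability of a perfect matching has the same limit. This completes the proof of Theorem~\ref{main}.

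In the third model, a rainbow decomposition requires every edge and every color to appear. This gives the upper bound in Theorem~\ref{rainbow}. For the lower bound we use the coupling lemma of Han and Yuan~\cite[Section~3]{HY}, which follows McDiarmid~\cite{McD}. It concerns any hypergraph on a finite set $\Omega$ with edges of size at most $k$. It states that a randomly $k$-colored $\Omega_p$ is at least as likely as $(\Omega\times[k])_{p/k}$ to contain a rainbow edge. Applying it to the hypergraph of triangle decompositions finishes the proof.\qed

\section{Concluding Remarks}\label{sec:rem}

We mention three problems that our arguments leave open.

The first is the hitting time for Steiner systems with other parameters. Our boosters have about one new vertex per triangle, and this is why they are spread at density $O(1/n)$. For larger blocks we do not know a gadget with the corresponding property.

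The second is how far the base graphs in Theorem~\ref{hit} can be from complete. Our $\alpha$ is very small, and we have not tried to optimize it.

The third concerns the $K_r$-factor question of~\cite{HY}, which we have not treated. There the colors lie on the edges of a random graph, so overlapping cliques are dependent. It would be interesting to adapt Theorem~\ref{spread} to that setting and find the rainbow hitting time.

\appendix
\section{Fractional decompositions}

We use the notation of Section~\ref{sec:spread}. The proof corrects uniform weights by local gadgets, as in~\cite{BKLMO,GKLO}.

\begin{lem}\label{frac}
There is an absolute constant $\beta\in(0,1/10]$ such that the following holds for small $\alpha$. Assume \textup{(T1)} and \textup{(T2)}, and let $E_i\subseteq H\subseteq E_i\cup Y_i$ as graphs, where $1\le i<m$. In the tripartite case, assume that in-degrees and out-degrees in $H$ differ by $O(\alpha\rho_in)$. Then the triangles of $\cT$ in $H$ can be given weights in $[0,2/(\rho_i^2n)]$ with total $1+O(\alpha)$ at every edge of $H$.
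\end{lem}

\begin{proof}
Put $q=\rho_i$. For a weighting $\phi$ of triangles, let $\partial\phi(e)$ be the total at the edge $e$. Let $\phi_0$ give weight $1/(q^2n)$ to each triangle of $\cT$ in $H$, and put $\delta=\mathbf 1_H-\partial\phi_0$. By (T1) and (T2), $|\delta|\le20\beta$.

For each $e=uv\in H$, we define a random homomorphism from a graph $J$ on at most $30$ vertices. It sends one edge to $e$ and all others into $E_i$. To \emph{extend} a partial map means to choose the remaining images in turn, each uniformly from the set counted in (T2), where $Q=E_i$ and $U$ consists of the images of the earlier neighbors.

If $K=K_n$, let $J=K_5$ and extend from $e$. Give weight $-1/6$ to the triangles of $J$ with exactly one vertex in $e$, and $1/3$ to the others. The expected image $\phi_e$ of this weighting satisfies $\partial\phi_e=\mathbf 1_e$.

In the tripartite case, let $e$ be directed from $u$ to $v$, and choose $z\in V_0$ uniformly. Choose independent uniform directed walks in $E_i$: a walk $Q$ from $z$ to $u$, and walks $P_u,P_v$ from $u,v$ to $z$. Each has the only possible length $l\in\{2,3,4\}$, and (T2) gives at least a constant times $q^ln^{l-1}$ choices for it. Attach discs, as in Section~\ref{sec:abs}, to the closed walks $QeP_v$ and $QP_u$, and extend the map to these discs. Give black triangles weight $1$ and white triangles weight $-1$ in the first disc, and the opposite weights in the second. The expected image $\phi_e$ satisfies
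\[
\partial\phi_e=\mathbf 1_e+\omega_v-\omega_u,
\]
where $\omega_u(f)$ is the expected number of times that $P_u$ uses $f$. Note that $\omega_u$ depends only on $u$. Counting the walks through $f$ by (T1) gives $\sum_u\omega_u(f)=O(1/(qn))$.

In both cases, $\phi_e$ is supported on triangles of $\cT$ in $H$. If $J$ has $a$ vertices and $b$ edges, then each homomorphism has probability $O(n^{2-a}q^{1-b})$. By (T1), there are $O(n^{a-3}q^{b-3})$ injective homomorphisms $J\to H$ that send a given triangle of $J$ to a given triangle $t$. The $O(n^{a-4})$ non-injective ones are negligible, as $q=n^{-o(1)}$. At most three graphs $J$ occur. Hence
\[
\sum_{e\in H}|\phi_e(t)|\le\frac{C}{q^2n}
\]
for an absolute constant $C\ge1$ that does not depend on $\beta$.

Take $\beta=1/(20C)$ and $\phi=\phi_0+\sum_e\delta(e)\phi_e$. Then $0\le\phi\le2/(q^2n)$. If $K=K_n$, we have $\partial\phi=\mathbf 1_H$. In the tripartite case, every triangle enters and leaves each of its vertices once. So the inflow minus the outflow of $\delta$ at $u$ equals $d_H^-(u)-d_H^+(u)$. Therefore
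\[
\partial\phi-\mathbf 1_H=\sum_u\big(d_H^-(u)-d_H^+(u)\big)\omega_u,
\]
which is $O(\alpha)$ at every edge.
\end{proof}

\end{document}
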